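\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}

\title[Concave dispersion]{Carleson's problem for concave dispersion\\ in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<a<1$. We show that $e^{it(-\Delta)^{a/2}}f$ converges almost everywhere to $f$ for all $f\in H^s(\R^2)$ if $s>a/3$, and that this fails if $s<a/3$. The convergence follows from sharp $L^2$ estimates, relative to fractal measures, for the extension operator of a negatively curved surface. The exponent in these estimates is determined by the order of contact of the surface with lines.
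\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and $a>0$, $a\neq1$. We are concerned with the propagator
\[
U_af(x,t)=(2\pi)^{-d}\int e^{i(x\cdot\xi+t|\xi|^a)}\widehat f(\xi)\,d\xi,\quad x\in\R^d .
\]
Carleson's problem asks for which $s$ one has
\begin{equation}\label{conv}
\lim_{t\to0}U_af(x,t)=f(x)\quad\text{a.e.\ for every } f\in H^s(\R^d).
\end{equation}
We first recall what is known.

For the Schr\"odinger equation ($a=2$) the critical exponent is $\frac d{2(d+1)}$. In one dimension this is due to Carleson \cite{C} and Dahlberg and Kenig \cite{DK}. In higher dimensions the necessity was shown by Bourgain \cite{B}, and the sufficiency by Du, Guth, and Li \cite{DGL} ($d=2$) and Du and Zhang \cite{DZ} ($d\ge3$). Cho and Ko \cite{CK} extended the positive result in the plane to $a>1$.

Less is known in the concave case $0<a<1$. Cowling \cite{Co} proved \eqref{conv} for $s>a/2$ in every dimension, using only the size of the phase. Walther showed that the critical exponent is $a/4$ when $d=1$ \cite{W1}, and that $s>a/4$ suffices for radial data when $d\ge2$ \cite{W2}. For general data in the plane, the range between $a/4$ and $a/2$ has, to our knowledge, remained open. This includes $a=1/2$, the case of linearized gravity waves on deep water.

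The difficulty is that the graph of $|\xi|^a$ over $\R^2$ is negatively curved when $0<a<1$. For the model phase $\xi_1\xi_2$ the theorem of Du, Guth, and Li is false: Rogers, Vargas, and Vega \cite{RVV} showed that its critical exponent is $1/2$. Hence nonvanishing curvature alone cannot improve on Cowling's result.

\begin{defn}
Let $0<\alpha\le n$. For a positive Borel measure $\nu$ on $\R^n$ we put
\[
\langle\nu\rangle_\alpha=\sup_{z\in\R^n,\,r>0}r^{-\alpha}\nu(B(z,r)),
\]
and we write $\nu\in\mathfrak C^n(\alpha)$ when this number is finite.
\end{defn}

\subsection*{The maximal estimate}
From now on $d=2$. Our main result determines the critical exponent, which is neither $a/4$ nor $a/2$.

\begin{thm}\label{main}
Let $0<a<1$. If $s>a/3$, then
\begin{equation}\label{max}
\big\|\sup_{0\le t\le1}|U_af(\cdot,t)|\big\|_{L^2(\R^2)}\le C\|f\|_{H^s(\R^2)}
\end{equation}
and \eqref{conv} holds. If $s<a/3$, both \eqref{max} and \eqref{conv} fail.
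\end{thm}

Thus the critical exponent for water waves is $1/6$. We do not decide the endpoint $s=a/3$, nor do we treat $d\ge3$. The proof also bounds the divergence set. Here $f$ and $U_af$ are defined pointwise by their Littlewood--Paley series.

\begin{cor}\label{div}
Let $0<a<1$, $a/3<s\le1$, and $f\in H^s(\R^2)$. Then $U_af(x,t)\to f(x)$ as $t\to0$ for all $x$ outside a set of Hausdorff dimension at most $6(1-s)/(3-a)$.
\end{cor}

\subsubsection*{Extension estimate relative to $\nu\in\mathfrak C^3(\alpha)$}
We deduce these results from an estimate for the operator
\[
E_\phi g(z)=\int e^{i(x\cdot\xi+t\phi(\xi))}g(\xi)\,d\xi,\quad z=(x,t)\in\R^2\times\R .
\]

\begin{defn}
Let $\phi$ be a smooth real function on an open set $\Omega\subset\R^2$ with $\det\nabla^2\phi<0$. We say $\phi$ is \emph{hyperbolic of type $k$} if $k$ is the least integer such that
\begin{equation}\label{type}
\sum_{j=2}^k|\partial_v^j\phi(\xi)|\neq0\quad\text{for all }(\xi,v)\in\Omega\times\mathbb S^1 .
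\end{equation}
If $v\ne0$ and $\partial_v^2\phi(\xi)=0$, the line in $\R^3$ spanned by $(v,\partial_v\phi(\xi))$ is called an \emph{asymptotic direction} at $\xi$.
\end{defn}

So $k$ is the highest order of contact of the graph with a line. There are two asymptotic directions at each point, hence $k\ge3$. The function $|\xi|^a$ has type $3$ (Lemma \ref{power}).

\begin{thm}\label{ext}
Let $\phi$ be hyperbolic of type $k$ on $\Omega$, let $\Omega_\circ\subset\Omega$ be compact, and let $0<\alpha<3$. For every $\epsilon>0$ there is a constant $C$ such that
\begin{equation}\label{ext-est}
\int_{\R^2\times[0,R]}|E_\phi g|^2\,d\nu\le CR^{1-\frac{3-\alpha}k+\epsilon}\langle\nu\rangle_\alpha\|g\|_2^2
\end{equation}
for all $R\ge1$, $\nu\in\mathfrak C^3(\alpha)$, and $g\in L^2$ supported in $\Omega_\circ$.
\end{thm}

For $2\le\alpha<3$ the exponent is optimal for every such $\phi$ (Proposition \ref{nec1}). When $k=3$ it equals $\alpha/3$, the exponent obtained in \cite{DZ} for the elliptic paraboloid. As $k\to\infty$ it tends to the trivial exponent $1$, which is optimal for $\xi_1\xi_2$ when $\alpha\ge2$; see \cite{BEH} for quadrics of mixed signature.

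\subsubsection*{The method}
We follow the scheme that Ham, Ko, and Lee \cite{HKL} used for circular averages (see also \cite{KLO,GOS}). The maximal function is replaced by an integral against an $\alpha$-dimensional measure in a slab of space-time. A Bourgain--Guth decomposition \cite{BG} separates a trilinear part, controlled by \cite{BCT}. The remaining pieces are rescaled together with the measure, within a class of normalized phases. As in \cite{DZ}, we sum these pieces by $L^6$ decoupling for a curve. Proposition \ref{key} below is an affine invariant form of the Du--Zhang argument.

On a negatively curved surface some of the pieces are long rectangles in an asymptotic direction. Such rectangles are familiar from \cite{BMV,GMO}. Rescaling them causes a loss if $\nu$ concentrates on thin plates normal to that direction. The new step is to remove this loss. A count of intersections in the manner of C\'ordoba \cite{Cor} shows that, at given scales, each point need only be charged to plates of one direction (Lemma \ref{plate}). By \eqref{type}, that direction is nearly asymptotic only on a few small discs of frequencies (Lemma \ref{sublevel}). We then make a Whitney decomposition away from these discs, which depends on the point.

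\subsubsection*{Organization of the paper}
Section \ref{sec2} contains an estimate for normalized phases and arbitrary measures. In Section \ref{sec3} we use it to prove Theorem \ref{ext}, the positive part of Theorem \ref{main}, and Corollary \ref{div}. Other homogeneous phases are treated there as well. The counterexamples are in Section \ref{sec4}.

\section{Weighted estimates for normalized phases}\label{sec2}

The goal of this section is Proposition \ref{key}. We fix $\epsilon\in(0,1)$ and an integer $m\ge10$ with $(m-3)\epsilon\ge2$. At the end we choose a small dyadic number $\ell$, and then a large power $K$ of $16$. We set
\[
\delta=\ell^{m-3},
\]
and always assume $K^{-1/4}\le\delta^2$. In this section implicit constants depend only on $\epsilon$ and $m$. A constant $C_\ell$ may also depend on $\ell$, and $C_K$ on $\ell$ and $K$.

\subsection{Charts}

\subsubsection*{Normalization}
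Let $D=[-10,10]^2$ and $D_\circ=[-1,1]^2$, and let $c_\circ>0$ be a sufficiently small absolute constant. We denote by $\fS$ the class of smooth real functions $\phi$ on $D$ such that the derivatives of $\phi-\xi_1\xi_2$ of order at most $2$ vanish at the origin, and those of order at most $m$ are bounded by $c_\circ$ on $D$.

Let $\phi$ be any smooth function. For a triple $\fc=(\xi_\circ,A,\beta)$ with $A\in GL_2(\R)$ and $\beta>0$, we set
\begin{align*}
\phi_\fc(\eta)&=\beta^{-1}\big(\phi(\xi_\circ+A\eta)-\phi(\xi_\circ)-\nabla\phi(\xi_\circ)\cdot A\eta\big),\\
L_\fc(x,t)&=\big(A^\intercal(x+t\nabla\phi(\xi_\circ)),\,\beta t\big),\qquad T_\fc=L_\fc^{-1}([-1,1]^3).
\end{align*}
We call $\fc$ a \emph{chart} for $\phi$ if $\xi_\circ+AD$ lies in the domain of $\phi$ and $\phi_\fc\in\fS$. In that case
\begin{equation}\label{null}
A^\intercal\nabla^2\phi(\xi_\circ)A=\beta\begin{pmatrix}0&1\\1&0\end{pmatrix}.
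\end{equation}
We say the chart \emph{covers} a set $\tau$ if $\tau\subset\xi_\circ+AD_\circ$. With $g_\fc(\eta)=|\det A|^{1/2}g(\xi_\circ+A\eta)$, we have $\|g_\fc\|_2=\|g\|_2$ and
\begin{equation}\label{cov}
|E_\phi g(z)|=|\det A|^{1/2}\,|E_{\phi_\fc}g_\fc(L_\fc z)|.
\end{equation}
Charts can be composed. If $\fc'=(\eta_\circ,A',\beta')$ is a chart for $\phi_\fc$, then $\fc''=(\xi_\circ+A\eta_\circ,AA',\beta\beta')$ is a chart for $\phi$, and $L_{\fc''}=L_{\fc'}L_\fc$.

For a measure $\nu$ on $\R^3$ let $\nu^*(S)=\sup_z\nu(z+S)$. For $\phi\in\fS$ and $R\ge1$ we define
\[
[\nu]_{\phi,R}=\sup\big\{\beta\,\nu^*(T_\fc)\,\nu^*(\beta R\,T_\fc):\ \fc\text{ is a chart for }\phi,\ \beta R\ge1\big\}.
\]
Let $\nu_\fc$ be the push-forward of $\nu$ under $L_\fc$. Composition of charts gives
\begin{equation}\label{mono}
\beta\,[\nu_\fc]_{\phi_\fc,\beta R}\le[\nu]_{\phi,R}
\end{equation}
if $\beta R\ge1$. The chart $(0,\mathrm{Id},1)$ gives
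\begin{equation}\label{id}
\nu^*([-1,1]^3)\,\nu^*([-R,R]^3)\le[\nu]_{\phi,R}.
\end{equation}

\begin{prop}\label{key}
Let $\phi\in\fS$ and $R\ge1$. Let $\nu$ be a finite measure on $\R^2\times[0,R]$, and let $g\in L^2$ be supported in $D_\circ$. Then
\[
\int|E_\phi g|^2\,d\nu\lesssim R^\epsilon\big(\nu^*([-1,1]^3)\,[\nu]_{\phi,R}\big)^{1/3}\|g\|_2^2 .
\]
\end{prop}

The charts needed in the proof come from the next lemma.

\begin{lem}\label{chart}
Let $\phi\in\fS$, $B\ge1$, $\xi_\circ\in[-6,6]^2$, and $v=(1,v_2)$ with $|v_2|\le2$. Suppose $0<r^{m-2}\le h\le r$ and
\[
|\partial_v^2\phi(\xi_\circ)|\le Bh/r,\qquad|\partial_v^j\phi(\xi_\circ)|\le Bhr^{2-j},\quad3\le j<m .
\]
If $r$ is small enough in terms of $m$ and $B$, then $\{\xi_\circ+\eta_1rv+\eta_2he_2:\eta\in BD_\circ\}$ is covered by a chart with $rh\le\beta\le C(m,B)\,rh$.
\end{lem}

\begin{proof}
Constants here may depend on $B$. For $|\eta|\le1/r$ let
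\[
\psi(\eta)=(rh)^{-1}\phi(\xi_\circ+\eta_1rv+\eta_2he_2).
\]
Then $\partial_1^j\partial_2^l\psi=r^{j-1}h^{l-1}\partial_v^j\partial_2^l\phi$. This is $O(r^{j+l-2})$ if $l\ge1$, and $O(r)$ if $(j,l)=(m,0)$. With the hypothesis, we see that $\nabla^2\psi(0)=O(1)$, that the derivatives of order $3,\dots,m-1$ are $O(r)$ at the origin, and that those of order $m$ are $O(r)$ everywhere.

We have $\det\nabla^2\psi(0)=\det\nabla^2\phi(\xi_\circ)=-\kappa^2$ with $1/2\le\kappa\le2$. So there is a matrix $S=O(1)$ with $|\det S|=1$ and $\frac12\langle\nabla^2\psi(0)S\eta,S\eta\rangle=\kappa\eta_1\eta_2$. Choose a constant $\Lambda\ge2$ such that $BD_\circ\subset\Lambda SD_\circ$. Put $A=\Lambda\,[rv,he_2]\,S$ and $\beta=\Lambda^2\kappa rh$. By Taylor's theorem, $\phi_\fc-\eta_1\eta_2$ is $O(r)$ in $C^m(D)$. Hence $\fc=(\xi_\circ,A,\beta)$ is a chart when $r$ is small.
\end{proof}

\subsubsection*{Induction quantity}
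Let $Q$ run over the half-open cubes of the grid $K\mathbb Z^3$. With $z_Q$ the center of $Q$, we set
\[
w(z)=(1+|z|/K)^{-10},\qquad w_Q=w(\cdot-z_Q),\qquad\|F\|_Q=\|Fw_Q\|_6 ,
\]
and
\[
\cN_\nu(F)=\sum_Q\nu(Q)^{2/3}\|F\|_{L^6(Q)}^2 .
\]
Since $\|F\|_Q^2\lesssim\sum_{n\in\mathbb Z^3}(1+|n|)^{-20}\|F\|_{L^6(Q+Kn)}^2$, we have
\begin{equation}\label{tail}
\sum_Q\nu(Q)^{2/3}\|F\|_Q^2\lesssim\sup_{y\in\R^3}\cN_\nu(F(\cdot+y)).
\end{equation}
A translation of $E_\phi g$ amounts to multiplying $g$ by a unimodular function, so the supremum in \eqref{tail} is harmless.

If $\widehat F$ is supported in $B(0,10)$, then $|F|w_Q\le(|F|w_Q)*\varphi$ for a fixed rapidly decaying $\varphi$. By Young's inequality,
\begin{equation}\label{bern}
\|F\|_{L^\infty(Q)}\lesssim\|F\|_Q\lesssim\min\big(\|Fw_Q\|_1,\|Fw_Q\|_2\big).
\end{equation}

Let $\fQ(R)$ be the least constant such that
\[
\cN_\nu(E_\phi g)\le\fQ(R)\,[\nu]_{\phi,R}^{1/3}\,\|g\|_2^2
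\]
for all $\phi,\nu,g$ as in Proposition \ref{key}. From \eqref{id}, \eqref{bern}, and Plancherel's theorem in $x$, we get the crude bound
\begin{equation}\label{crude}
\fQ(R)\le C_KR .
\end{equation}

\subsubsection*{Rescaling}
By H\"older's inequality, $\cN_\nu$ can only increase when cubes are merged. This is why rescaling costs no power of $K$.

\begin{lem}\label{scale}
Let $\phi,\nu,g$ be as in Proposition \ref{key}. If the support of $g$ is covered by a chart $\fc=(\xi_\circ,A,\beta)$ with $\beta R\ge1$, then
\[
\sum_Q\nu(Q)^{2/3}\|E_\phi g\|_Q^2\lesssim\fQ(\beta R)\,[\nu]_{\phi,R}^{1/3}\,\|g\|_2^2 .
\]
\end{lem}

\begin{proof}
By \eqref{tail} it suffices to bound $\cN_\nu(E_\phi g)$. From \eqref{null} we have $|\det A|\sim\beta$ and $|\det L_\fc|\sim\beta^2$. Since $\xi_\circ+AD\subset D$, we also have $\|L_\fc\|\lesssim1$.

Group the cubes $Q$ according to the cube $Q'$ of the grid which contains $L_\fc z_Q$. Then $L_\fc Q$ lies in the concentric dilate $CQ'$. H\"older's inequality in each group and \eqref{cov} give
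\begin{align*}
\cN_\nu(E_\phi g)&\le\sum_{Q'}\nu_\fc(CQ')^{2/3}\|E_\phi g\|_{L^6(L_\fc^{-1}(CQ'))}^2\\
&\lesssim\beta^{1/3}\sum_{Q'}\nu_\fc(Q')^{2/3}\|E_{\phi_\fc}g_\fc\|_{Q'}^2 .
\end{align*}
The measure $\nu_\fc$ is supported in $\R^2\times[0,\beta R]$, and $g_\fc$ in $D_\circ$. The lemma follows from \eqref{tail}, the definition of $\fQ$, and \eqref{mono}.
\end{proof}

\subsection{Trilinear estimate}
For the rest of the section we fix $\phi,\nu,g$ as in Proposition \ref{key}, and write
\[
F=E_\phi g,\qquad F_\tau=E_\phi(g\chi_\tau).
\]
A \emph{cap} is a dyadic square $q\subset D_\circ$ of side $K^{-1}$. Its center is denoted by $\xi_q$. Three caps are \emph{transversal} if the points $\nabla\phi(\xi_{q_i})$ form a triangle of area at least $C_0K^{-1}$. We take the absolute constant $C_0$ so large that the normals $(-\nabla\phi,1)$ at arbitrary points of the three doubled caps have determinant at least $K^{-1}$ in absolute value.

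We use the theorem of Bennett, Carbery, and Tao \cite{BCT} in the following form. Let $q_1,q_2,q_3$ be transversal and $R\ge K^2$. If $\widehat{G_i}$ is supported in the $R^{-1}$-neighborhood of the graph of $\phi$ over $q_i$, then for any cube $B$ of side $O(R)$
\begin{equation}\label{bct}
\int_B|G_1G_2G_3|\le C_KR^{\epsilon-\frac32}\prod_{i=1}^3\|G_i\|_2 .
\end{equation}
The constant is uniform in $\phi\in\fS$.

\begin{lem}\label{tri}
If $q_1,q_2,q_3$ are transversal and $R\ge K^2$, then
\[
\sum_Q\nu(Q)^{2/3}\prod_{i=1}^3\|F_{q_i}\|_Q^{2/3}\le C_KR^\epsilon[\nu]_{\phi,R}^{1/3}\|g\|_2^2 .
\]
\end{lem}

\begin{proof}
Group the cubes $Q$ into a grid of cubes $B$ of side $\sim R$, and keep those $B$ which meet $\R^2\times[0,R]$. Let $\zeta_B$ be a Schwartz function adapted to $B$, with $|\zeta_B|\ge1$ on $B$ and with Fourier support in $B(0,R^{-1})$. Put
\[
M_i(B)=\int\|\zeta_BF_{q_i}(\cdot+y)\|_2\,w(y)\,dy .
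\]
By Minkowski's inequality and Plancherel's theorem in $x$,
\begin{equation}\label{orth}
\sum_BM_i(B)^2\le C_KR\,\|g\|_2^2 .
\end{equation}
By \eqref{bern}, $\|F_{q_i}\|_Q\lesssim\int|F_{q_i}(z+y)|w(y)\,dy$ for all $z\in Q$. We multiply these three inequalities, integrate in $z$, and apply \eqref{bct} to the functions $\zeta_BF_{q_i}(\cdot+y_i)$. This yields
\[
\sum_{Q\subset B}\prod_{i=1}^3\|F_{q_i}\|_Q\le C_KR^{\epsilon-\frac32}\prod_{i=1}^3M_i(B).
\]
On the other hand, $\sum_{Q\subset B}\nu(Q)^2\le C_K[\nu]_{\phi,R}$ by \eqref{id}. By H\"older's inequality the cubes $Q\subset B$ contribute at most
\[
C_KR^{\epsilon-1}[\nu]_{\phi,R}^{1/3}\prod_{i=1}^3M_i(B)^{2/3}.
\]
We sum over $B$ using H\"older's inequality and \eqref{orth}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

\subsubsection*{Decomposition}
We introduce two families of unions of caps. They depend on $\phi$ but not on $Q$.

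Let $p(\xi)$ be the small root of
\begin{equation}\label{root}
\partial_1^2\phi(\xi)+2p\,\partial_1\partial_2\phi(\xi)+p^2\partial_2^2\phi(\xi)=0 ,
\end{equation}
and set $\varrho=\partial_1\phi+p\,\partial_2\phi$. Both $p$ and $\varrho-\xi_2$ are $O(c_\circ)$ in $C^1(D)$, with absolute constants. In particular $\partial_2\varrho\ge1/2$. For a dyadic interval $I\subset[-1,1]$ with $\delta\le|I|\le\ell$ and $j\in\mathbb Z$, let $\tau(I,j)$ be the union of the caps $q$ with
\[
\xi_q\in I\times\R,\qquad j\delta\le\varrho(\xi_q)<(j+1)\delta .
\]
We also form the corresponding sets with the two coordinates interchanged. Let $\cT_1$ consist of those sets, of either kind, which are covered by a chart with $\delta^2\le\beta\le\delta$. Each cap lies in $O(|\log\ell|)$ members of $\cT_1$.

Let $\cT_2$ consist of the caps and the dyadic squares of side $K^{-1/4}$ in $D_\circ$. By Lemma \ref{chart} with $r=h=K^{-1/4}$, each member of $\cT_2$ is covered by a chart with $K^{-1/2}\le\beta\lesssim K^{-1/2}$.

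We recall the decoupling inequality of Bourgain and Demeter \cite{BD} for plane curves. Suppose $\|y\|_{C^3}\lesssim1$ and $|y''|\ge\delta$ on an interval of length at most $1$, which is partitioned into intervals $J$ of length $K^{-1/4}$. If $\widehat{G_J}$ is supported in the $O(K^{-1/2})$-neighborhood of the graph of $y$ over $J$, then
\begin{equation}\label{dec}
\Big\|\sum_JG_J\Big\|_{L^6(\R^2)}\le C_\ell K^{\epsilon/8}\Big(\sum_J\|G_J\|_{L^6(\R^2)}^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{decomp}
If $\ell$ is small enough, then for every $Q$
\begin{align*}
\|F\|_{L^6(Q)}^2\lesssim{}&\ell^{-1}|\log\ell|\sum_{\tau\in\cT_1}\|F_\tau\|_Q^2+C_\ell K^{\epsilon/4}\sum_{\tau\in\cT_2}\|F_\tau\|_Q^2\\
&+K^8\sum_{q_1,q_2,q_3\ \mathrm{transversal}}\ \prod_{i=1}^3\|F_{q_i}\|_Q^{2/3}.
\end{align*}
\end{lem}

\begin{proof}
Let $H=\max_q\|F_q\|_Q$. Call a cap \emph{significant} if $\|F_q\|_Q\ge K^{-2}H$. There are $4K^2$ caps, so
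\begin{equation}\label{insig}
\sum_{q\text{ not significant}}\|F_q\|_Q\le4H .
\end{equation}
If three significant caps are transversal, then
\[
\|F\|_{L^6(Q)}\lesssim K^2H\le K^4\prod_{i=1}^3\|F_{q_i}\|_Q^{1/3},
\]
and we are done. So we assume there is no such triple.

\emph{Step 1: the significant caps lie near a curve.}
Among the points $\nabla\phi(\xi_q)$ with $q$ significant, take two at maximal distance. According as this distance is smaller or larger than $K^{-1/2}$, either trivially or by the area condition, all these points lie within $O(K^{-1/2})$ of a line through the two. Interchanging the coordinates if necessary, we find $b,c$ with $|b|\le1$ and $|c|\le3$ such that
\[
|\partial_1\phi+b\,\partial_2\phi-c|\lesssim K^{-1/2}
\]
on the significant caps. The function $\partial_1\phi+b\,\partial_2\phi$ is close to $\xi_2+b\xi_1$. So over $|u|\le2$ its level set at height $c$ is a graph $(u,y(u))$ with $|y|\le6$, $|y'|\le2$, and $\|y\|_{C^{m-1}}\lesssim1$. On the significant caps $|\xi_2-y(\xi_1)|\lesssim K^{-1/2}$. We set
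\[
\gamma(u)=(u,y(u),\gamma_3(u)),\qquad\gamma_3(u)=\phi(u,y(u)).
\]

On each dyadic interval of length $\ell$ in $[-1,1]$, let $P$ be a Taylor polynomial of $\gamma''$ of degree $m-4$. Then $|\gamma''-P|\le C_1\delta$ with $C_1\lesssim1$. The part of this interval where $|P|\le(C_1+2)\delta$ has at most $m$ components. Let $Z$ be the union of the dyadic intervals of length $\delta$ in $[-1,1]$ which meet one of these parts. Then
\[
|\gamma''|\lesssim\delta\ \text{ on }Z,\qquad|\gamma''|\ge2\delta\ \text{ on }[-1,1]\setminus Z .
\]
Moreover, $Z$ is a disjoint union of $O(\ell^{-1}|\log\ell|)$ dyadic intervals $I$ with $\delta\le|I|\le\ell$.

\emph{Step 2: the flat arcs.}
Let $I$ be one of these intervals, and let $V(u)=(1,y'(u))$. Along the curve,
\[
\gamma_3'=V\cdot\nabla\phi,\qquad\gamma_3''=\langle\nabla^2\phi\,V,V\rangle+y''\partial_2\phi .
\]
Hence $\langle\nabla^2\phi\,V,V\rangle=O(\delta)$ on $I$. The left side of \eqref{root} has derivative at least $1$ in $p\in[-2,2]$, so $y'(u)=p(u,y(u))+O(\delta)$. Therefore $\varrho(u,y(u))=\gamma_3'(u)+O(\delta)$, and this varies by $O(\delta)$ on $I$. It follows that the significant caps over $I$ belong to $O(1)$ of the sets $\tau(I,j)$. Since $\partial_2\varrho\ge1/2$, each of these sets lies in
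\[
\{\xi:\ \xi_1\in I,\ |\xi_2-y(\xi_1)|\lesssim\delta\}.
\]

We claim that these sets belong to $\cT_1$. Let $u_\circ$ be the center of $I$, $\xi_\circ=(u_\circ,y(u_\circ))$, and $v=V(u_\circ)$. For $u\in I$ we have $V(u)=v+O(\delta)$ and $(u,y(u))=\xi_\circ+(u-u_\circ)v+O(\delta)$. Thus $\partial_v^2\phi(\xi_\circ+uv)=O(\delta)$ for $|u|\le|I|/2$. Taylor's theorem and the equivalence of norms on polynomials of degree $m-3$ give
\[
|\partial_v^i\phi(\xi_\circ)|\lesssim|I|^{2-i}\big(\delta+|I|^{m-2}\big)\lesssim\delta|I|^{2-i},\quad2\le i<m .
\]
So Lemma \ref{chart} applies with $r=|I|$, $h=\delta$, and $B\lesssim1$. It provides a chart which covers our sets and satisfies $\delta^2\le\beta\lesssim\ell\delta$. For small $\ell$ the claim follows.

\emph{Step 3: the curved arcs.}
Let $F_\tau'$ denote the sum of $F_q$ over the significant caps $q\subset\tau$. Divide $[-1,1]\setminus Z$ into dyadic intervals $I'$ of length $\delta^2$. On each $I'$, either $|y''|\ge\delta$ throughout or $|\gamma_3''|\ge\delta$ throughout. Let $\zeta_Q$ have Fourier support in $B(0,K^{-1})$ and satisfy $\chi_Q\le|\zeta_Q|\lesssim w_Q$.

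If $J\subset I'$ is a dyadic interval of length $K^{-1/4}$, then $\zeta_QF'_{J\times\R}$ has Fourier support in the $O(K^{-1/2})$-neighborhood of $\gamma(J)$. We apply \eqref{dec} in $(x_1,x_2)$ in the first case and in $(x_1,t)$ in the second. We then integrate in the remaining variable, using Minkowski's inequality. The significant caps over $J$ lie in $O(1)$ dyadic squares of side $K^{-1/4}$. Therefore
\[
\|F'_{I'\times\R}\|_{L^6(Q)}\le C_\ell K^{\epsilon/8}\Big(\sum_{\tau\in\mathcal U_2}\|F_\tau'\|_Q^2\Big)^{1/2},
\]
where $\mathcal U_2\subset\cT_2$ is the family of the squares of side $K^{-1/4}$.

Let $\mathcal U_1\subset\cT_1$ be the family of the $O(\ell^{-1}|\log\ell|)$ sets found in Step 2. Summing over $I$ and $I'$, we get
\[
\|F\|_{L^6(Q)}\lesssim H+\sum_{\tau\in\mathcal U_1}\|F_\tau'\|_Q+C_\ell K^{\epsilon/8}\Big(\sum_{\tau\in\mathcal U_2}\|F_\tau'\|_Q^2\Big)^{1/2}.
\]
Each of $\mathcal U_1,\mathcal U_2$ consists of disjoint sets. By \eqref{insig} we may replace $F_\tau'$ by $F_\tau$ at the cost of $C_\ell K^{\epsilon/8}H$. Since $H^2\le\sum_{\tau\in\cT_2}\|F_\tau\|_Q^2$, the Cauchy--Schwarz inequality completes the proof.
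\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $R\ge K^2$. We multiply the inequality of Lemma \ref{decomp} by $\nu(Q)^{2/3}$ and sum over $Q$. Lemma \ref{scale} applies to each $F_\tau$, and Lemma \ref{tri} to the last term. In view of the overlap of $\cT_1$ and $\cT_2$, we obtain
\begin{align*}
\fQ(R)\le{}&C\ell^{-1}|\log\ell|^2\sup_{\delta^2\le\beta\le\delta}\fQ(\beta R)\\
&+C_\ell K^{\epsilon/4}\sup_{K^{-1/2}\le\beta\le CK^{-1/2}}\fQ(\beta R)+C_KR^\epsilon .
\end{align*}
Fix $R'\ge1$, and let $\mathfrak M=\sup_{1\le R\le R'}R^{-\epsilon}\fQ(R)$. This is finite by \eqref{crude}. Using \eqref{crude} for $R<K^2$, and $\delta^\epsilon\le\ell^2$, we get
\[
\mathfrak M\le\big(C\ell|\log\ell|^2+C_\ell K^{-\epsilon/4}\big)\mathfrak M+C_K .
\]
We choose $\ell$, and then $K$, so that the factor in parentheses is at most $1/2$. Both choices depend only on $\epsilon$ and $m$. Hence $\fQ(R)\lesssim R^\epsilon$. Finally, by \eqref{bern},
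\[
\int|F|^2\,d\nu\lesssim\sup_Q\nu(Q)^{1/3}\sum_Q\nu(Q)^{2/3}\|F\|_Q^2 ,
\]
and the proposition follows from \eqref{tail}.
\end{proof}

\section{Proofs of Theorem \ref{ext} and the maximal estimates}\label{sec3}

We first prove Theorem \ref{ext}. Then we pass to maximal functions by linearization. From here on, constants may depend on $\phi$, $\Omega_\circ$, $\alpha$, and $\epsilon$.

\subsection{Proof of Theorem \ref{ext}}
We may assume that $R$ is large, that $\langle\nu\rangle_\alpha\le1$, and, by monotone convergence, that $\nu$ is a finite measure on $\R^2\times[0,R]$. Covering by balls, we see that
\begin{equation}\label{box}
\nu(S)\lesssim h^{\alpha-3}|S|
\end{equation}
for every rectangular box $S$ whose sides are at least $h$.

For $0<h\le r$, an \emph{$(h,r)$-plate} is a set
\[
P=\{z:\ |z-z_\circ|\le r,\ |n\cdot(z-z_\circ)|\le h\},\quad|n|=1 .
\]
We write $\bn_P$ for the line spanned by $n$, and $\angle$ for the angle between two lines. The next lemma improves on \eqref{box} once a single direction is excluded at each point.

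\begin{lem}\label{plate}
Let $0<h\le r$ and $0<\theta\le1$. There is a Borel map $\bn=\bn_{h,r,\theta}$ from $\R^3$ to the lines through the origin, taking finitely many values, such that
\[
\nu\big(\{z\in P:\ \angle(\bn(z),\bn_P)\ge\theta\}\big)\lesssim hr^2(\theta hr)^{\frac{\alpha-3}2}
\]
for every $(h,r)$-plate $P$.
\end{lem}

\begin{proof}
Let $M=hr^2(\theta hr)^{(\alpha-3)/2}$. If $\theta r\le h$, then $\nu(P)\lesssim M$ by \eqref{box}, and a constant map will do. So let $\theta r>h$.

We choose $(h,r)$-plates $P_1,P_2,\dots$ successively so that
\[
Y_i=P_i\setminus(P_1\cup\dots\cup P_{i-1})
\]
satisfies $\nu(Y_i)\ge M$, for as long as this is possible. The process stops because $\nu$ is finite. Let $Y_0$ be the complement of the chosen plates. We set $\bn=\bn_{P_i}$ on $Y_i$ for $i\ge1$, and let $\bn$ be constant on $Y_0$.

Let $P$ be any $(h,r)$-plate. Then $\nu(P\cap Y_0)<M$. For $\vartheta=2^j\theta\le\pi/2$, $j\ge0$, consider the plates $P_i$ which meet $P$ and satisfy $\vartheta\le\angle(\bn_{P_i},\bn_P)<2\vartheta$. They all lie in one box of dimensions $C\vartheta r\times Cr\times Cr$. Since the $Y_i$ are disjoint, \eqref{box} shows that their number is
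\[
O\big(M^{-1}\vartheta r^3(\vartheta r)^{\alpha-3}\big).
\]
Each of them meets $P$ within a box of dimensions $Ch\times Ch\vartheta^{-1}\times Cr$. Thus
\[
\nu(P\cap Y_i)\lesssim h^2r\vartheta^{-1}h^{\alpha-3}.
\]
Together these plates contribute at most a constant times
\[
M^{-1}h^2r^4(\vartheta hr)^{\alpha-3}=2^{j(\alpha-3)}M .
\]
Since $\alpha<3$, we can sum over $j$.
\end{proof}

Fix a compact neighborhood $\Omega_1\subset\Omega$ of $\Omega_\circ$. The following is the only place where \eqref{type} is used.

\begin{lem}\label{sublevel}
Let $\bn$ be a line through the origin and $0<\sigma\le1$. The set of $\xi\in\Omega_1$ at which an asymptotic direction makes an angle less than $\sigma^{k-2}$ with $\bn$ is covered by $O(1)$ discs of radius $\sigma$.
\end{lem}

\begin{proof}
Call the set $W$, and let $\theta=\sigma^{k-2}$. We may assume that $\theta$ is small and $W\neq\emptyset$. Since $\nabla\phi$ is bounded on $\Omega_1$, the line $\bn$ is spanned by a vector $(v,c)$ with $|v|=1$, and
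\[
|\partial_v\phi-c|+|\partial_v^2\phi|\lesssim\theta\quad\text{on }W.
\]
After a rotation, $v=e_1$. It suffices to cover the part of $W$ within a small fixed distance of a given point $\xi_\circ\in W$.

The Hessian is nondegenerate and $\partial_1^2\phi(\xi_\circ)$ is small, so $|\partial_1\partial_2\phi|\gtrsim1$ near $\xi_\circ$. Hence the level set of $\partial_1\phi$ through $\xi_\circ$ is a graph $\xi_2=y(\xi_1)$ there, with uniformly bounded derivatives. Along it $y'=-\partial_1^2\phi/\partial_1\partial_2\phi$. The points of $W$ under consideration therefore satisfy
\[
|\xi_2-y(\xi_1)|\lesssim\theta,\qquad|y'(\xi_1)|\lesssim\theta .
\]
Differentiating the identity $\partial_1\phi(u,y(u))=\partial_1\phi(\xi_\circ)$ up to $k-1$ times, and using \eqref{type}, we get
\[
1\lesssim\sum_{j=2}^k|(\partial_1^j\phi)(u,y(u))|\lesssim\sum_{j=1}^{k-1}|y^{(j)}(u)| .
\]
So the domain of $y$ splits into $O(1)$ intervals, on each of which one of $|y'|,\dots,|y^{(k-1)}|$ is bounded below. By Rolle's theorem and van der Corput's sublevel set estimate, the set where $|y'|\lesssim\theta$ consists of $O(1)$ intervals of length $O(\theta^{1/(k-2)})=O(\sigma)$. Since $\theta\le\sigma$, the lemma follows.
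\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Let $\fS$ be the class of Section \ref{sec2} for the given $\epsilon$. Let $\sigma_0$ be a small dyadic constant, and let $\sigma_*\sim R^{-1/k}$ be dyadic. We consider the dyadic squares $\tau$ which meet $\Omega_\circ$ and have side $\sigma\in[\sigma_*,\sigma_0]$.

By Taylor's theorem, if $\sigma_0$ is small, each $\tau$ is covered by a chart $\fc_\tau=(\xi_\tau,\sigma S_\tau,\beta_\tau)$ for $\phi$. Here $\xi_\tau$ is the center of $\tau$, $\|S_\tau\|+\|S_\tau^{-1}\|\lesssim1$, and $\beta_\tau\sim\sigma^2$. The set $\tau^*=\xi_\tau+\sigma S_\tau D$ lies in $\Omega_1$ and has diameter $O(\sigma)$. Note that $\beta_\tau R\ge1$.

\emph{Whitney decomposition.}
For $\tau$ of side $\sigma>\sigma_*$, put $\theta=\sigma^{k-2}$. Let $X_\tau$ be the set of $z$ with the following property: for all dyadic $1\le h\le r\le R$, the line $\bn_{h,r,\theta}(z)$ makes an angle at least $\theta$ with both asymptotic directions at every point of $\tau^*$. For $\tau$ of side $\sigma_*$, let $X_\tau=\R^3$.

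Fix $z$. By Lemma \ref{sublevel}, for each $\sigma$ there are $O(\log^2R)$ squares of side $\sigma$ with $z\notin X_\tau$. The maximal squares with $z\in X_\tau$ are disjoint and cover $\Omega_\circ$. Each of them has side $\sigma_0$, or has a parent $\tau'$ with $z\notin X_{\tau'}$. So there are $O(\log^3R)$ of them. Writing $g_\tau=g\chi_\tau$, we conclude that
\[
|E_\phi g(z)|^2\lesssim\log^3R\,\sum_\tau\chi_{X_\tau}(z)|E_\phi g_\tau(z)|^2 .
\]
Since $\sum_\tau\|g_\tau\|_2^2\lesssim\log R\,\|g\|_2^2$ and $\epsilon$ is arbitrary, it suffices to show
\begin{equation}\label{goal}
\int_{X_\tau}|E_\phi g_\tau|^2\,d\nu\lesssim R^{1-\frac{3-\alpha}k+\epsilon}\|g_\tau\|_2^2 .
\end{equation}

\emph{The smallest squares.}
Let $\sigma=\sigma_*$. The Fourier transform of $E_\phi g_\tau$ is supported in a ball of radius $O(\sigma)$. So $|E_\phi g_\tau|^2\lesssim|E_\phi g_\tau|^2*\varphi_\sigma$, where $\varphi_\sigma(z)=\sigma^3(1+\sigma|z|)^{-20}$. We have
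\[
\varphi_\sigma*\nu(x,t)\lesssim\sigma^{3-\alpha}(1+|t|/R)^{-10}.
\]
By Plancherel's theorem the left side of \eqref{goal} is $O(R\sigma_*^{3-\alpha}\|g_\tau\|_2^2)$, as required.

\emph{The other squares.}
Let $\sigma>\sigma_*$, and let $\omega$ be the restriction of $\nu$ to $X_\tau$. Let $\fc=(\xi_\circ,A,\beta)$ be the composition of $\fc_\tau$ with any chart for $\phi_{\fc_\tau}$, and suppose $\beta R\ge1$. Then $\xi_\circ\in\tau^*$ and $\|A\|\lesssim1$.

Label the columns $v_1,v_2$ of $A$ so that $|v_1|\ge|v_2|$. By \eqref{null} they span the two null lines of $\nabla^2\phi(\xi_\circ)$. These lines are uniformly transversal, so
\[
\beta\sim|\det A|\sim|v_1||v_2|,\qquad|T_\fc|\sim\beta^{-2}.
\]
Put $h=|v_1|^{-1}$ and $r=|v_2|^{-1}$, so that $hr\sim\beta^{-1}$. We cut
\[
T_\fc=\{z:\ |z\cdot(v_i,\partial_{v_i}\phi(\xi_\circ))|\le1\ (i=1,2),\ |t|\le\beta^{-1}\}
\]
into $O(h)$ pieces of height at most $r$ in $t$. This shows that $T_\fc$ is covered by $(h,r)$-plates of total volume $O(|T_\fc|)$, whose normal is an asymptotic direction at $\xi_\circ$. By dilation, the same holds for $\beta R\,T_\fc$ with $(\beta Rh,\beta Rr)$-plates. All four lengths lie between $C^{-1}$ and $CR$. So at the cost of a constant we may replace them by dyadic numbers in $[1,R]$.

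By Lemma \ref{plate} and the definition of $X_\tau$,
\[
\omega^*(T_\fc)\lesssim\beta^{-2}(\theta\beta^{-1})^{\frac{\alpha-3}2},\qquad
\omega^*(\beta R\,T_\fc)\lesssim\beta R^3(\theta\beta R^2)^{\frac{\alpha-3}2}.
\]
Therefore $\beta\,\omega^*(T_\fc)\,\omega^*(\beta R\,T_\fc)\lesssim R^3(\theta R)^{\alpha-3}$, whatever the shape of the chart. Let $\widetilde\omega$ be the push-forward of $\omega$ under $L_{\fc_\tau}$. We have shown that
\[
[\widetilde\omega]_{\phi_{\fc_\tau},\beta_\tau R}\lesssim\sigma^{-2}R^3(\theta R)^{\alpha-3}.
\]
The set $T_{\fc_\tau}$ is covered by $O(\sigma^{-1})$ balls of radius $\sigma^{-1}$, so $\widetilde\omega^*([-1,1]^3)\lesssim\sigma^{-1-\alpha}$. Now \eqref{cov} and Proposition \ref{key} give
\begin{align*}
\int|E_\phi g_\tau|^2\,d\omega&\lesssim R^\epsilon\sigma^2\big(\sigma^{-3-\alpha}R^3(\theta R)^{\alpha-3}\big)^{1/3}\|g_\tau\|_2^2\\
&=R^{1+\epsilon}\Big(\frac\sigma{\theta R}\Big)^{\frac{3-\alpha}3}\|g_\tau\|_2^2 .
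\end{align*}
Since $k\ge3$ and $\sigma\gtrsim R^{-1/k}$, we have $\sigma/(\theta R)=\sigma^{3-k}R^{-1}\lesssim R^{-3/k}$. This proves \eqref{goal}.
\end{proof}

\subsection{Estimates for the maximal function}
The argument does not use rotational symmetry. Let $\Phi$ be a positive smooth function on $\R^2\setminus\{0\}$ which is homogeneous of degree $a\in(0,1)$ and hyperbolic of type $k$. Let $U_\Phi$ be the propagator with $\Phi(\xi)$ in place of $|\xi|^a$.

\begin{thm}\label{hom}
Let $0<\alpha\le2$ and $\mu\in\mathfrak C^2(\alpha)$. If $2s>2-\alpha+a\big(1-\frac{3-\alpha}k\big)$, then
\[
\big\|\sup_{0\le t\le1}|U_\Phi f(\cdot,t)|\big\|_{L^2(d\mu)}\lesssim\langle\mu\rangle_\alpha^{1/2}\|f\|_{H^s},
\]
and $U_\Phi f(x,t)\to f(x)$ as $t\to0$ for $\mu$-almost every $x$.
\end{thm}

\begin{proof}
Write $f=f_0+\sum_{\lambda}f_\lambda$, where $\widehat{f_0}$ is supported in $|\xi|\le1$ and $\widehat{f_\lambda}$ in $\lambda/2\le|\xi|\le2\lambda$, with $\lambda\ge1$ dyadic. Any $G$ with Fourier support in the unit disc satisfies $\|G\|_{L^2(d\mu)}\lesssim\langle\mu\rangle_\alpha^{1/2}\|G\|_2$. Expanding $e^{it\Phi}$ in a power series, we get the maximal estimate for $f_0$.

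For $\lambda\ge1$ let $g(\xi)=\lambda^2\widehat{f_\lambda}(\lambda\xi)$. Then $\|g\|_2\sim\lambda\|f_\lambda\|_2$ and
\[
U_\Phi f_\lambda(x,t)=(2\pi)^{-2}E_\Phi g(\lambda x,\lambda^at).
\]
Let $\mathbf t:\R^2\to[0,1]$ be a Borel function, and let $\nu$ be the push-forward of $\mu$ under $x\mapsto(\lambda x,\lambda^a\mathbf t(x))$. Then $\langle\nu\rangle_\alpha\le\lambda^{-\alpha}\langle\mu\rangle_\alpha$. We apply Theorem \ref{ext} with $R=\lambda^a$, and take the supremum over $\mathbf t$. This gives
\[
\int\sup_{0\le t\le1}|U_\Phi f_\lambda(x,t)|^2\,d\mu(x)\lesssim\lambda^{2-\alpha+a(1-\frac{3-\alpha}k)+\epsilon}\langle\mu\rangle_\alpha\|f_\lambda\|_2^2 .
\]
Summation in $\lambda$ proves the maximal estimate. By a translation in time the same bound holds for $-1\le t\le0$. So the Borel set
\begin{equation}\label{bad}
\Big\{x:\ \sum_\lambda\sup_{|t|\le1}|U_\Phi f_\lambda(x,t)|=\infty\Big\}
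\end{equation}
is $\mu$-null. Outside this set $U_\Phi f(x,\cdot)$ is a uniformly convergent sum of continuous functions, and the convergence follows.
\end{proof}

\begin{lem}\label{power}
For $0<a<1$, the function $\Phi(\xi)=|\xi|^a$ is hyperbolic of type $3$.
\end{lem}

\begin{proof}
By rotation and homogeneity it suffices to consider $\xi=e_1$. The Hessian there has eigenvalues $a(a-1)<0$ and $a>0$. For a unit vector $v=(v_1,v_2)$, expanding $(1+2uv_1+u^2)^{a/2}$ in $u$ gives
\[
\partial_v^2\Phi=a\big(1-(2-a)v_1^2\big),\qquad\partial_v^3\Phi=a(a-2)v_1\big(3-(4-a)v_1^2\big).
\]
If the first expression vanishes, then $v_1^2=1/(2-a)$, and the second equals $2a(a-1)v_1\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{div}]
For $k=3$ the condition in Theorem \ref{hom} reads $s>1-(3-a)\alpha/6$. Taking $\alpha=2$ and $d\mu=dx$, we get the positive part of Theorem \ref{main}. The negative part is the case $k=3$ of Proposition \ref{nec2} below.

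If $6(1-s)/(3-a)<\alpha\le2$, the set \eqref{bad} is null for every $\mu\in\mathfrak C^2(\alpha)$. Frostman's lemma gives Corollary \ref{div}.
\end{proof}

\section{Necessary conditions}\label{sec4}

Both counterexamples come from one rectangle along a line of maximal contact. Let $\phi$ be hyperbolic of type $k$. Since $k$ is minimal, there are $\xi_\circ\in\Omega$ and a unit vector $v$ such that $\partial_v^j\phi(\xi_\circ)=0$ for $2\le j<k$. For a small constant $c>0$ and large $R$, let
\[
\tau=\{\xi_\circ+\eta_1v+\eta_2v^\perp:\ |\eta_1|\le cR^{-\frac1k},\ |\eta_2|\le cR^{\frac1k-1}\}.
\]
On $\tau$, the function $\phi$ differs from its first order Taylor polynomial at $\xi_\circ$ by
\[
O(|\eta_1|^k+|\eta_1\eta_2|+\eta_2^2)=O(c^2R^{-1}).
\]
Let $T$ be the set of $(x,t)$ with $0\le t\le R$ and
\[
|v\cdot(x+t\nabla\phi(\xi_\circ))|\le R^{\frac1k},\qquad|v^\perp\cdot(x+t\nabla\phi(\xi_\circ))|\le R^{1-\frac1k}.
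\]
If $c$ is small, then
\begin{equation}\label{knapp}
|E_\phi\chi_\tau|\gtrsim|\tau|\sim R^{-1}\ \text{ on }T,\qquad|T|\sim R^2 .
\end{equation}

\begin{prop}\label{nec1}
Let $2\le\alpha<3$, and suppose $\Omega_\circ$ contains a neighborhood of $\xi_\circ$. Then \eqref{ext-est} fails for every $\epsilon<0$.
\end{prop}

\begin{proof}
Let $d\nu=R^{(\alpha-3)/k}\chi_T\,dz$. Since $2\le\alpha<3$,
\[
\nu(B(z,r))\lesssim R^{\frac{\alpha-3}k}r^2\min(r,R^{\frac1k})\le r^\alpha .
\]
By \eqref{knapp}, $\int|E_\phi\chi_\tau|^2\,d\nu\gtrsim R^{(\alpha-3)/k}\sim R^{1-(3-\alpha)/k}\|\chi_\tau\|_2^2$.
\end{proof}

The next proposition and Theorem \ref{hom} show that $a(k-1)/(2k)$ is the critical exponent for almost everywhere convergence of $U_\Phi f$.

\begin{prop}\label{nec2}
Let $\Phi$ be as in Theorem \ref{hom}, and let $s<a(k-1)/(2k)$. Then there are $f\in H^s(\R^2)$ and a sequence $t_j\to0$ in $(0,1]$ such that $\sup_j|U_\Phi f(x,t_j)|=\infty$ on a set of positive measure.
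\end{prop}

\begin{proof}
We may assume $s\ge0$. Take $\xi_\circ$ and $v$ as above, with $\phi=\Phi$. We first check that $v\cdot\nabla\Phi(\xi_\circ)\neq0$. By Euler's identity, $\nabla^2\Phi(\xi_\circ)\xi_\circ=(a-1)\nabla\Phi(\xi_\circ)$. If $v\cdot\nabla\Phi(\xi_\circ)=0$, then both $\xi_\circ$ and $v$ are orthogonal to the nonzero vector $\nabla^2\Phi(\xi_\circ)v$, so they are parallel. This gives
\[
a(a-1)\Phi(\xi_\circ)=\langle\nabla^2\Phi(\xi_\circ)\xi_\circ,\xi_\circ\rangle=0,
\]
a contradiction.

Consequently, among the $x$-slices of $T$ at the integer times $1\le t\le R$ there are $\gtrsim R^{1-1/k}$ disjoint ones. The union $Y$ of all these slices thus satisfies $|Y|\gtrsim R^{2-1/k}$ and $Y\subset B(0,CR)$.

Choose $a'\in(0,a)$ with $2s<a'(1-1/k)$. For dyadic $\lambda\ge1$ let $R=\lambda^{a'}$. The numbers $n\lambda^{-a}$, with $\lambda$ dyadic and $n$ an integer in $[1,\lambda^{a'}]$, can be arranged in a sequence $t_j\to0$.

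Suppose that $\sup_j|U_\Phi f(\cdot,t_j)|$ is finite almost everywhere for every $f\in H^s$. By Nikishin's theorem (see \cite[Chapter VI]{GR}), there are a constant $C$ and a set $G\subset B(0,1)$ of positive measure such that
\begin{equation}\label{weak}
\big|\{x\in G:\ \sup_j|U_\Phi f(x,t_j)|>\rho\}\big|\le C\rho^{-2}\|f\|_{H^s}^2
\end{equation}
for all $\rho>0$ and $f\in H^s$.

For large $\lambda$, let $\widehat f(\xi)=\lambda^{-2}\chi_\tau(\xi/\lambda)$. Then $\|f\|_{H^s}^2\sim\lambda^{2s-2}R^{-1}$. By \eqref{knapp}, $\sup_j|U_\Phi f(\cdot,t_j)|\gtrsim R^{-1}$ on the set $\lambda^{-1}Y\subset B(0,1)$. Averaging over translations, we find a translate of $\lambda^{-1}Y$ which meets $G$ in measure $\gtrsim|G|\,\lambda^{-2}|Y|$. Applying \eqref{weak} to the corresponding translate of $f$, we get $\lambda^{-2}R^{2-1/k}\lesssim\lambda^{2s-2}R$. That is, $\lambda^{a'(1-1/k)}\lesssim\lambda^{2s}$, which is false for large $\lambda$.
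\end{proof}

\end{document}
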